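\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\et}{\acute{e}t}
\newcommand{\Pet}{\Pi^{\et}_\infty}
\newcommand{\Ptr}{\Pi^{\et}_{<\infty}}
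\newcommand{\Phat}{\widehat{\Pi}_\infty}
\newcommand{\TopC}{\mathbf{Top}_{\bC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Shape}{Shape}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[The uncompleted \'etale homotopy type]{On the uncompleted \'etale homotopy type of complex stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carchedi proved that the \'etale homotopy type of a higher stack over $\bC$ and the homotopy type of its underlying topological stack have the same profinite completion. We determine what happens when the completion is removed. First, we prove a comparison theorem for all higher stacks with arbitrary truncated coefficients. For finitely presented higher Artin stacks, it shows that the protruncated \'etale homotopy type depends only on the underlying topological stack. Second, we show that no such theorem holds for untruncated coefficients. In fact, two normal projective complex varieties of dimension at least two have equivalent \'etale homotopy types, as pro-spaces, if and only if they are isomorphic as schemes.
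\end{abstract}

\maketitle

\section{Introduction}

The \'etale homotopy type was designed by Artin and Mazur \cite{AM} as an algebraic substitute for the space of complex points of a variety. It is therefore a basic question how closely the two are related when both are available. Artin and Mazur showed that they have the same profinite completion. Carchedi attached a pro-space $\Pet(F)$ to every higher stack $F$, and extended their result as follows.

\begin{theorem}[{\cite[Theorem 4.13]{Car}}]\label{thm:car}
For every higher stack $F$ on the \'etale site of affine schemes of finite type over $\bC$, with underlying topological stack $F_{top}$, the natural map
$$c_F:\Pi_\infty(F_{top})\to\Pet(F)$$
becomes an equivalence after profinite completion.
\end{theorem}

This describes the maps from $\Pet(F)$ to $\pi$-finite spaces, and it leaves the rest of the pro-space undetermined. For instance, it does not account for the infinite cyclic \'etale cover of a nodal cubic.

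The closest later result is the stratified Riemann existence theorem of Barwick, Glasman and Haine \cite{BGH}. With their homotopy theorem, it recovers the uncompleted \'etale homotopy pro-groups of a complex scheme $X$. Its input is the space $X_{an}$ together with all of its algebraic stratifications, and so includes the Zariski topology. In degree one, Yu and Zhang \cite{YZ} compare the topological and pro-\'etale fundamental groups, and observe that the first does not determine the second.

In this paper we remove the profinite completion from the \'etale side of Theorem \ref{thm:car}. The answer has two halves. For truncated coefficients, the topology of a finitely presented higher Artin stack suffices, and no stratification is needed. For arbitrary coefficients, the whole Zariski topology is needed, because it can be read off from $\Pet$.

\subsection{The comparison theorems}
Our statements involve two constructions.

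\medskip
\textbf{Protruncation:} A space is \emph{truncated} if it is $n$-truncated for some $n$. Restricting the functor $\Hom(\Pet(F),\cdot)$ to truncated spaces gives the \emph{protruncated \'etale homotopy type} $\Ptr(F)$, as in \cite{BGH}. It retains all homotopy pro-groups, and cohomology with coefficients in any local system. Profinite spaces form a full subcategory of protruncated spaces. We write $\Phat(\cT)$ for the profinite completion of the homotopy type of a topological stack $\cT$.

\medskip
\textbf{Topological normalization:} Let $F$ be a finitely presented higher Artin stack (Definition \ref{dfn:fp}), for example a scheme of finite type, and let $\cT=F_{top}$. We will see that the underlying topological stack $\cT^\nu$ of the normalization of $F$ depends only on $\cT$. Put $\cT_0=\cT^\nu$, $\cT_1=(\cT_0\times_{\cT}\cT_0)^\nu$, and in general let $\cT_k$ be the normalization of the $k^{th}$ matching object. This is a semi-simplicial stack over $\cT$.

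\begin{theorem}\label{thm:A}
\leavevmode
\begin{itemize}
\item[1)] Let $V$ be a truncated space. The map
$$c_F^*:\Hom(\Pet(F),V)\to\Hom(\Pi_\infty(F_{top}),V)$$
is an equivalence for all higher stacks $F$ if and only if all the groups $\pi_n(V,v)$, $n\ge1$, are locally finite.
\item[2)] For every higher stack $F$ there is a natural equivalence of protruncated spaces
$$\Ptr(F)\simeq\colim_{N\to F}\Phat(N_{an}),$$
where $N$ ranges over the normal affine schemes mapping to $F$.
\item[3)] If $F$ is a finitely presented higher Artin stack and $\cT=F_{top}$, then
$$\Ptr(F)\simeq\colim_k\Phat(\cT_k).$$
In particular, for two such stacks, any equivalence $F_{top}\simeq G_{top}$ induces an equivalence $\Ptr(F)\simeq\Ptr(G)$. If $F$ is normal, then $\Ptr(F)\simeq\Phat(F_{top})$.
\end{itemize}
\end{theorem}

Part 1) extends Theorem \ref{thm:car} to the largest possible class of truncated coefficients, and parts 2) and 3) give the correct formula for the remaining ones. The invariance in 3) fails for homotopy equivalences, and it fails without finite presentation (Example \ref{ex:sharp}).

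One would like to drop the truncation too, and to compute $\Pet(F)$ itself from $F_{top}$. Our main result shows that this is impossible, even for smooth projective surfaces.

\begin{theorem}\label{thm:B}
Let $X$ and $Y$ be integral quasi-projective $\bC$-schemes of positive dimension. If $\Pet(X)\simeq\Pet(Y)$ as pro-spaces, then the normalizations of $X$ and $Y$ are homeomorphic in the Zariski topology.
\end{theorem}

Koll\'ar, Lieblich, Olsson and Sawin proved that a normal proper complex variety of dimension at least two is determined as a scheme by its Zariski topological space \cite[Main Theorem B]{KLOS}. Conversely, $\Pet(X)$ depends only on the scheme $X$. We obtain:

\begin{corollary}\label{cor:B}
Let $X$ and $Y$ be normal projective complex varieties of dimension at least two. Then $\Pet(X)\simeq\Pet(Y)$ if and only if $X$ and $Y$ are isomorphic as schemes.
\end{corollary}

Thus, for these varieties, the profinite completion in Theorem \ref{thm:car} turns a complete invariant into a homotopy invariant. Earlier reconstruction theorems start from the entire \'etale topos \cite{Voe,CHW}, or from the \'etale homotopy type of a hyperbolic variety over a finitely generated field \cite{SS}. Here the ground field is algebraically closed and the varieties may be simply connected. A recent preprint of Castle and O'Gorman \cite{CO} extends \cite{KLOS} to quasi-projective varieties, and can be combined with Theorem \ref{thm:B} in the same way. We do not know whether Theorem \ref{thm:B} holds without quasi-projectivity.

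\subsection{Overview of our approach}
Theorem \ref{thm:A} is proved in Section \ref{sec:trunc}. Parts 1) and 2) follow fairly quickly from Theorem \ref{thm:car}, the profiniteness theorem of Artin and Mazur, and descent along finite maps. For part 3) we extend the profiniteness theorem, and the topological invariance of normalization, to higher stacks.

The proof of Theorem \ref{thm:B} is independent of that section. It starts from the fact that $\Pet(X)$ is the shape of an $\infty$-topos which has not been hypercompleted. Wieland observed that the Sullivan conjecture detects the failure of hypercompleteness for the classifying $\infty$-topos of $\bZ_p$ \cite[Warning 7.2.2.31]{HTT}. We use the same phenomenon to see the Galois group of the function field $K$ of $X$. There are three steps.
\begin{itemize}
\item[1)] The pro-$p$ elements of the Galois groups of the residue fields of $X$, modulo specialization, give a profinite set $L(X)$. Using $K$-theory and a theorem of Broto, Levi and Oliver, we show that $L(X)$ is an invariant of $\Pet(X)$, compatibly with pro-$p$ subgroups (Section \ref{sec:loops}).
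\item[2)] Using Kummer theory, we construct enough open and closed subsets of $L(X)$ to separate these elements (Section \ref{sec:sep}).
\item[3)] By the focal subgroup theorem we then recover $\Hom(K^\times,\bZ_p)$, together with the inertia subgroups of the closed points. These determine the Zariski topology (Section \ref{sec:rec}).
\end{itemize}

\subsection{Conventions and notation}
We use the notation of \cite{Car}, and cite its 2015 arXiv version.
\begin{itemize}
\item[1.] A \emph{stack} is an $\infty$-sheaf on the \'etale site of affine schemes of finite type over $\bC$. The functor $F\mapsto F_{top}$ takes values in hypersheaves on the site $\TopC$ of \cite{Car}. It preserves colimits and finite limits, and sends a scheme $X$ to $X_{an}$.
\item[2.] $\cS$ is the $\infty$-category of spaces. A pro-space $Z$ is identified with the left exact functor $V\mapsto Z(V)=\Hom(Z,V)$. The shape of an $\infty$-topos sends $V$ to the global sections $\Gamma\Delta V$ of the constant sheaf.
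\item[3.] By \cite[Section 2.5]{Car}, $\Pet(F)(V)=\Hom(F,\Delta V)$, which we denote by $\Gamma(F;V)$. For a scheme, $\Pet(X)=\Shape(\Sh_\infty(X_{\et}))$.
\end{itemize}

\section{A protruncated comparison theorem}\label{sec:trunc}

In this section we treat normal stacks first, and then resolve an arbitrary stack by normal ones. We will twice use the following standard induction (compare \cite[Theorem 4.3]{AM} and \cite{Car,HHW}).

\begin{lemma}\label{lem:post}
Let $f:Z\to Z'$ be a map of pro-spaces and $V$ a truncated space. Suppose that $Z'(\tau_{\le1}V)\to Z(\tau_{\le1}V)$ is an equivalence. Suppose also that for all $n\ge2$ and $\tau:Z'\to\tau_{\le1}V$, the map $f$ is an isomorphism on cohomology with coefficients in $\tau^*\pi_nV$. Then $Z'(V)\to Z(V)$ is an equivalence.
\end{lemma}

\begin{proof}
We have $\tau_{\le n}V\simeq\tau_{\le n-1}V\times_E\tau_{\le1}V$, where $E\to\tau_{\le1}V$ is the fiberwise Eilenberg--MacLane space $K(\pi_nV,n+1)$. The fiber of $Z'(E)\to Z'(\tau_{\le1}V)$ over $\tau$ is an infinite loop space with $k^{th}$ homotopy group $H^{n+1-k}(Z';\tau^*\pi_nV)$, and likewise for $Z$. Hence $Z'(E)\simeq Z(E)$. We conclude by left exactness and induction on $n$.
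\end{proof}

For $\Pet(F)$, the cohomology groups in the lemma are \'etale cohomology groups of $F$ \cite[Section 3.2]{Car}.

\subsection{Normal stacks}

\begin{definition}\label{dfn:fp}
A stack has \textbf{level} $0$ if it is an affine scheme. A stack $F$ has level $n\ge1$ if $U\times_FU'$ has level $n-1$ for all affine $U,U'$ over $F$, and there is a smooth epimorphism $U\to F$ with $U$ affine. Here smoothness is defined on charts, as in \cite{TV}. A \textbf{finitely presented higher Artin stack} is a stack of some level. It is \textbf{normal} if such an atlas $U$ is normal.
\end{definition}

The stacks of level $n$ are closed under finite limits. Normalization of the reduction commutes with smooth base change, so each such $F$ has a normalization $F^\nu\to F$, which is finite and surjective.

\begin{proposition}\label{prop:normal}
If $F$ is a normal finitely presented higher Artin stack, then $\Ptr(F)$ is profinite. Hence there is a natural equivalence $\Ptr(F)\simeq\Phat(F_{top})$.
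\end{proposition}

\begin{proof}
The second assertion follows from the first by Theorem \ref{thm:car}. For schemes, the first is \cite[Theorem 11.1]{AM}. In general we may assume that $F$ is connected. Let $U_\bullet$ be the \v{C}ech nerve of an atlas $U\to F$. A connected normal stack is irreducible. It thus has generic geometric points, any two of which become equivalent over a larger field, and smooth maps preserve such points. We establish three facts.

(a) \emph{The cohomology of $F$ commutes with filtered colimits of abelian sheaves.} This holds for affine schemes. It follows in general by induction on the level, using the spectral sequence of $U_\bullet$.

(b) \emph{$H^q(F;M)=0$ for $q>0$ and every $\bQ$-vector space $M$.} This holds for normal affine schemes by profiniteness. By induction on the level, $H^*(F;M)$ is the cohomology of the complex $C^k=M^{\pi_0(U_k)}$. Define $s:C^{k+1}\to C^k$ as follows. If $\xi$ is a generic geometric point of a component of $U_k$, the fiber of $d_0:U_{k+1}\to U_k$ over $\xi$ is $U\times_F\xi$. It is nonempty and has finitely many connected components. Let $s\phi(\xi)$ be the average of $\phi$ over these components. The fiber depends only on the image of $\xi$ in $F$, and the face maps are smooth. Therefore $sd^0=\mathrm{id}$ and $sd^{i+1}=d^is$, so $s$ is a contracting homotopy in positive degrees.

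(c) \emph{Every connected component $F'$ of a torsor over $F$ under a discrete group is finite over $F$.} Since $U$ is normal, $U'=U\times_FF'$ is a disjoint union of finite \'etale $U$-schemes. Each component of $U'$ has open image in the irreducible stack $F'$, and so meets the generic fiber of $U'\to F'$. That fiber is also a fiber of $U\to F$, so it is quasi-compact. Hence $U'$ has finitely many components.

Now apply Lemma \ref{lem:post} to the map from $\Pet(F)$ to its profinite completion. By (c), every torsor under a discrete group is trivialized by a finite Galois cover, which gives the first hypothesis. The local systems $M$ in the second hypothesis have finite monodromy. The map on cohomology is an isomorphism for finite $M$, and so for torsion $M$ by (a). If $M$ is rational, both sides vanish in positive degrees; for $F$, apply (b) to a finite Galois cover trivializing $M$. The general case follows from the exact sequence
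$$0\to M_{tors}\to M\to M\otimes\bQ\to M\otimes\bQ/\bZ\to0.$$
\end{proof}

\subsection{Finite descent}

An augmented semi-simplicial stack $N_\bullet\to F$ is a \emph{finite hypercover} if the map from each $N_k$ to the $k^{th}$ matching object is representable, finite and surjective. The next lemma is a form of cohomological descent; see \cite{HHW,Cond} for much more general descent results.

\begin{lemma}\label{lem:desc}
For a finite hypercover and a truncated space $V$, we have $\Gamma(F;V)\simeq\lim_k\Gamma(N_k;V)$.
\end{lemma}

\begin{proof}
Since colimits of stacks are universal, we may assume that $F$ is an affine scheme. Let $\pi_k:N_k\to F$ be the projections. It suffices to show that the map $\Delta V\to\lim_k\pi_{k*}\Delta V$ of truncated sheaves on $F_{\et}$ is an equivalence on stalks. The terms are uniformly truncated, so the limit commutes with stalks. A finite scheme over a strictly local scheme is a disjoint union of strictly local schemes. The stalk at $\bar x$ is therefore the map $V\to\lim_kV^{N_{k,\bar x}}$, where $N_{k,\bar x}$ is the set of points of the fiber. In the semi-simplicial set $N_{\bullet,\bar x}$ the boundary of every simplex can be filled, so it is weakly contractible.
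\end{proof}

\subsection{Topological normalization}

For analytic spaces, the topological nature of normalization is well known; compare \cite[Section 4]{GMac}.

\begin{lemma}\label{lem:topnorm}
Let $\nu:N\to T$ and $\nu':N'\to T$ be maps of topological spaces. Suppose that each is homeomorphic, locally on $T$, to the normalization map of a reduced complex analytic space. Then there is a unique homeomorphism $N\cong N'$ over $T$.
\end{lemma}

\begin{proof}
Let $T^\circ$ be the open set where $T$ is a topological manifold. In any analytic chart it contains the smooth locus. At a point of $T^\circ$ the analytic germ is equidimensional, so its top local homology group is free on the set of branches, and hence there is one branch. Thus $\nu$ is a homeomorphism over $T^\circ$. A nowhere dense analytic subset does not disconnect a connected normal analytic space. It follows that $\pi_0(\nu^{-1}O)=\pi_0(O\cap T^\circ)$ for every open $O\subset T$. These sets determine $N$: the fiber over $t$ is $\lim_{O\ni t}\pi_0(\nu^{-1}O)$, and the components of the sets $\nu^{-1}O$ form a basis of the topology. This gives both existence and uniqueness.
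\end{proof}

\begin{proposition}\label{prop:topnorm}
Let $F$ and $G$ be finitely presented higher Artin stacks. Every equivalence $F_{top}\simeq G_{top}$ lifts uniquely to an equivalence $(F^\nu)_{top}\simeq(G^\nu)_{top}$.
\end{proposition}

\begin{proof}
Call a map in $\TopC$ a \emph{submersion} if it is locally a projection $B\times\bC^m\to B$. Call a map $\cA\to\cB$ of stacks on $\TopC$ a \emph{$0$-submersion} if its pullback to every space is a submersion of spaces. Call it an \emph{$n$-submersion} if for every space $B\to\cB$ there is an epimorphic $(n-1)$-submersion $T\to B\times_{\cB}\cA$ from a space, such that $T\to B$ is a submersion. By induction, these classes are closed under base change and composition, and the condition may be checked on an open cover of $B$. A map from a space to $F_{top}$ factors locally through the analytification of an affine scheme over $F$. Since $(\cdot)_{top}$ preserves finite limits and epimorphisms, induction on the level shows that it sends smooth maps to $n$-submersions, for $n$ large.

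We claim that if $T\to B$ is an $n$-submersion of spaces, then there is a surjective submersion $T'\to T$ such that $T'\to B$ is a submersion. This is clear for $n=0$. Otherwise, choose an epimorphic $(n-1)$-submersion $T''\to T$ such that $T''\to B$ is a submersion, and apply the inductive hypothesis to $T''\to T$.

Now identify $F_{top}$ and $G_{top}$ with one stack $\cT$, and choose atlases $U\to F$ and $U'\to G$. By the claim, there is a space $T$ with an epimorphism $T\to U_{an}\times_{\cT}U'_{an}$ whose two projections are submersions. In the same way there is an epimorphism $T_1\to T\times_{\cT}T$ from a space, whose two projections are submersions. The pullbacks of $(F^\nu)_{top}$ and $(G^\nu)_{top}$ to $T$, and to $T_1$, satisfy the hypothesis of Lemma \ref{lem:topnorm}. So they are uniquely isomorphic over $T$, and the two pullbacks of this isomorphism to $T_1$ agree. Both stacks are $0$-truncated over $\cT$, so the isomorphism descends uniquely.
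\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
1) Suppose that the homotopy groups of $V$ are locally finite. Both sides send colimits in $F$ to limits, so we may assume that $F=X$ is an affine scheme. Then $X_{an}$ has the homotopy type of a finite complex. Hence both sides commute with filtered colimits of $1$-truncated spaces, and both cohomology theories commute with filtered colimits of local systems. The groupoid $\tau_{\le1}V$ is a filtered colimit of finite groupoids, so Theorem \ref{thm:car} gives the first hypothesis of Lemma \ref{lem:post} for $c_X$. Each $\tau$ factors through a finite groupoid, so $\tau^*\pi_nV$ is a filtered union of finite local systems. Theorem \ref{thm:car} thus gives the second hypothesis too.

Conversely, suppose that $c_X^*$ is an equivalence for all smooth affine $X$. By Proposition \ref{prop:normal}, every map $X_{an}\to V$ factors through a $\pi$-finite space. Taking for $X$ the complement of $r$ points in $\mathbb A^1$ shows that $r$ elements of $\pi_1V$ generate a finite group. Taking the quadric $z_0^2+\dots+z_n^2=1$, which is homotopy equivalent to $S^n$, shows that $\pi_nV$ is torsion.

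2) Give affine schemes the topology generated by finite surjections. For truncated $V$, the presheaf $\Gamma(\cdot;V)$ is a truncated sheaf for this topology, by Lemma \ref{lem:desc}. Let $F'=\colim_{N\to F}N$, computed in presheaves. The map $F'\to F$ is an equivalence on every normal affine scheme, and so are its iterated diagonals. Every affine scheme is covered by a normal one, so $F'\to F$ becomes $\infty$-connective after sheafification. Hence
$$\Gamma(F;V)\simeq\lim_{N\to F}\Gamma(N;V),$$
and we apply Proposition \ref{prop:normal} to each $N$.

3) Let $N_0=F^\nu$, and let $N_k$ be the normalization of the $k^{th}$ matching object of the part already constructed. This is a finite hypercover of $F$ by normal finitely presented higher Artin stacks. Matching objects are finite limits, so $(N_k)_{top}=\cT_k$. The formula follows from Lemma \ref{lem:desc} and Proposition \ref{prop:normal}. By Proposition \ref{prop:topnorm} and induction on $k$, an equivalence $F_{top}\simeq G_{top}$ lifts to these semi-simplicial stacks. The last assertion is Proposition \ref{prop:normal}.
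\end{proof}

\begin{example}\label{ex:sharp}
Since $\mathbb G_m$ is normal, it has no nontrivial $\bZ$-torsor. The affine nodal cubic is homotopy equivalent to $\bC^\times$ and has one. So does the algebraic space $\mathbb A^1/\bZ$, which is smooth but not quasi-separated, and whose underlying topological stack is $\bC/\bZ\cong\bC^\times$.
\end{example}

\begin{remark}
For a scheme $X$ of finite type over $\bC$, the affine objects of $X_{\et}$ have bounded cohomological dimension, so Postnikov towers of hypersheaves converge \cite[Sections 2 and 3]{CM}. The hyper-\'etale homotopy type of \cite{Car} is then the functor $V\mapsto\lim_n\Ptr(X)(\tau_{\le n}V)$. By Theorem \ref{thm:A}, this pro-space is a homeomorphism invariant of $X_{an}$.
\end{remark}

\section{Loops in the \'etale homotopy type}\label{sec:loops}

In this section we extract Galois-theoretic information from the pro-space $\Pet(X)$. Fix a prime $p$. We write $Z^\wedge_p$ for the Bousfield--Kan completion of a space and $\bK$ for $p$-complete complex $K$-theory, and we put $V_k=\Omega^\infty(\bK/p^k)$. The components of $V_k$ are simply connected and their homotopy groups are finite $p$-groups, so $V_k$ is $p$-complete.

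Inverse systems are indexed by directed posets. By \emph{compactness} we mean the fact that an inverse system of nonempty finite groupoids has nonempty limit \cite[Appendix E]{SAG}.

\subsection{Layered categories}

A category is \emph{layered} if all its endomorphisms are invertible. Let $C$ be a finite layered category, with classifying space $|C|$. Its isomorphism classes form a poset, so we may choose a conservative functor $d:C\to[n]$. For a nonempty subset $\Sigma\subset[n]$, let $C_\Sigma$ be the finite groupoid of sections $\sigma:\Sigma\to C$ of $d$.

\begin{lemma}\label{lem:sd}
We have $|C|\simeq\colim_\Sigma C_\Sigma$. For every diagram of spectra $M$ on $C$, we have $\lim_CM\simeq\lim_\Sigma\lim_{\sigma\in C_\Sigma}M(\sigma(\max\Sigma))$.
\end{lemma}

\begin{proof}
Let $\sd C$ be the category fibered over the poset of all $\Sigma$ with fibers $C_\Sigma$, and let $\ell:\sd C\to C$ be the last vertex functor. It suffices to show that each category $\ell/c$ is weakly contractible. It has an endofunctor which appends $c$ to a chain, or replaces the last vertex by $c$ if that vertex lies over $d(c)$. This endofunctor receives natural transformations from the identity and from the constant functor at the chain $(c)$.
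\end{proof}

For a finite group $Q$, the category $\Fun(BQ,C)$ is again finite and layered, and $\Fun(BQ,C)_\Sigma=\Hom(BQ,C_\Sigma)$. Therefore
\begin{equation}\label{eq:sd}
|\Fun(BQ,C)|\simeq\colim_\Sigma\Hom(BQ,C_\Sigma),
\end{equation}
compatibly with the natural maps to $\Hom(BQ,|C|)$.

\begin{lemma}\label{lem:sullivan}
For a finite $p$-group $Q$, the natural map
$$|\Fun(BQ,C)|^\wedge_p\to\Hom(BQ,|C|^\wedge_p)$$
is an equivalence.
\end{lemma}

\begin{proof}
We use two results from the circle of the Sullivan conjecture. First, if $G$ is a finite groupoid, then $\Hom(BQ,G)^\wedge_p\simeq\Hom(BQ,G^\wedge_p)$ \cite[Proposition 2.1]{BLO1}. Second, let $E$ be a diagram of spaces on a finite poset. Suppose that for all subgroups $Q_0\subset Q$, the values of $\Hom(BQ_0,E)$ are $p$-complete, with finite mod $p$ cohomology in each degree. Then
$$\bigl(\colim\Hom(BQ,E)\bigr)^\wedge_p\simeq\Hom\bigl(BQ,(\colim E)^\wedge_p\bigr)$$
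by \cite[Proposition 4.2]{BLO2}. Apply this to $E(\Sigma)=(C_\Sigma)^\wedge_p$. The completion map of a finite groupoid is a mod $p$ homology equivalence, and such equivalences are preserved by colimits. So the result follows from Lemma \ref{lem:sd} and (\ref{eq:sd}).
\end{proof}

Let $\Lambda C$ be the category of pairs $(c,g)$, where $g$ is an automorphism of $c$ of $p$-power order. For large $m$ it equals $\Fun(B\bZ/p^m,C)$.

\begin{lemma}\label{lem:char}
Let $a$ and $b$ lie in different components of $\Lambda C$. Then there are $k$ and $u:|C|\to V_k$ such that $a^*u\ne b^*u$ in $\pi_0\Hom(B\bZ/p^m,V_k)$ for all large $m$.
\end{lemma}

\begin{proof}
We use the character theory of \cite{HKR} at height one. Fix $m\ge1$ with $\Lambda C=\Fun(BQ,C)$, where $Q=\bZ/p^m$. Then $\bK^0(BQ)=\bZ_p[t]/(t^{p^m}-1)$ and $\bK^1(BQ)=0$. Let $E$ be obtained from the ring spectrum $\bK^{BQ}$ by inverting $p$ and $1-t^{p^{m-1}}$, so that $\pi_0E=\bQ_p(\zeta_{p^m})$. For any space $Z$, the evaluation map $BQ\times\Hom(BQ,Z)\to Z$ induces
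$$E\otimes_{\bK}\bK^Z\to E^{\Hom(BQ,Z)}.$$
Let $G$ be a finite group whose elements of $p$-power order are killed by $p^m$. By Atiyah's theorem \cite{At}, $\bK^1(BG)=0$, and characters identify $\pi_0E\otimes_{\bZ_p}\bK^0(BG)$ with the functions on conjugacy classes of such elements. So the map is an equivalence for $Z=BG$, and hence for $Z=C_\Sigma$. Taking the finite limit over $\Sigma$ gives $E\otimes_{\bK}\bK^{|C|}\simeq E^{|\Lambda C|}$.

The characteristic function of the component of $a$ is therefore a linear combination of characters of elements of $\bK^0(|C|)$. For one such element $u$ we have $a^*u\ne b^*u$ in $\bK^0(BQ)$, and so modulo some $p^k$. Finally, the inflation maps $\bK^0(B\bZ/p^m)/p^k\to\bK^0(B\bZ/p^{m+1})/p^k$ are injective.
\end{proof}

\subsection{Constant sheaves on inverse limits}

The shape functor need not preserve inverse limits. We only need it to do so on two kinds of coefficients.

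\begin{lemma}\label{lem:limit}
Let $(C_i)$ be an inverse system of finite layered categories, and let $\cX=\lim_i\Fun(C_i,\cS)$, the limit being taken in $\infty$-topoi. The map
$$\colim_i\Hom(|C_i|,V)\to\Shape(\cX)(V)$$
is an equivalence in each of the following cases:
\begin{itemize}
\item[1)] $V=V_k$;
\item[2)] $V=|C|^\wedge_p$ with $C$ finite layered, and $(C_i)$ is the system $(B(P/N))_N$ of finite quotients of a finitely generated pro-$p$ group $P$.
\end{itemize}
\end{lemma}

\begin{proof}
Adjoin a least index $0$ with $C_0=*$. Write $\pi_i$ for the projections and $\pi_{ji}$, $j\ge i$, for the transition morphisms. By \cite[Theorem 6.3.3.1]{HTT}, $\cX$ is the limit of the underlying $\infty$-categories along the functors $\pi_{ji*}$. In particular $A\simeq\colim_i\pi_i^*\pi_{i*}A$ for every object $A$. Put
$$A_i=\colim_{j\ge i}\pi_{ji*}\Delta V.$$
Suppose that the transition direct images preserve these colimits. Then the $A_i$ define an object $A$ of $\cX$. The diagonal is cofinal among the pairs $i\le j$, so
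$$A\simeq\colim_{i\le j}\pi_i^*\pi_{ji*}\Delta V\simeq\colim_i\pi_i^*\Delta V\simeq\Delta V.$$
Hence $\Gamma\Delta V=A_0$, as required. It remains to check the supposition.

1) The direct images are right Kan extensions, so they are computed by limits over comma categories, which are finite and layered. The functor $\Omega^\infty$ preserves limits and filtered colimits. It is thus enough to show that $M\mapsto(\lim_DM)/p^k$ preserves filtered colimits of diagrams of $\bK$-modules, for $D$ finite layered. By Lemma \ref{lem:sd} we may take $D=BG$ with $G$ finite. The Tate spectrum $M^{tG}$ is a module over $KU^{tG}$, which is rational \cite[Section 19]{GM}. So $M^{hG}/p^k\simeq M_{hG}/p^k$, which preserves colimits.

2) By Lemma \ref{lem:sullivan}, for $N'\subset N$ the underlying space of $\pi_{N'N*}\Delta V$ is $|\Fun(B(N/N'),C)|^\wedge_p$. The group $N$ is finitely generated, so it has finitely many continuous homomorphisms to each automorphism group of $C$. The diagram defining $A_N$ is therefore eventually constant, and every functor preserves its colimit.
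\end{proof}

For a finitely generated pro-$p$ group $P$ and a pro-space $Z$, put
$$\cB P=\lim_N\Fun(B(P/N),\cS),\qquad M_P(Z)=\pi_0\Hom(\Shape(\cB P),Z).$$
Lemmas \ref{lem:sullivan} and \ref{lem:limit} give a bijection, natural in $P$ and $C$,
\begin{equation}\label{eq:MP}
M_P(|C|^\wedge_p)\cong\pi_0\Fun^{cts}(BP,C).
\end{equation}
Here $\Fun^{cts}$ denotes the category of functors which factor through some $B(P/N)$. For $P=\bZ_p$ this category is $\Lambda C$.

\subsection{Loops of a scheme}

Let $X$ be a scheme of finite type over $\bC$. A \emph{geometric point} $\bar x$ is a point $x$ with an algebraic closure $\Omega$ of $k(x)$. These form a category $\Gal(X)$, in which a morphism $\bar y\to\bar x$ is a map $\Spec\Omega\to\Spec\cO^{sh}_{X,\bar y}$ over $X$. We need the following form of exodromy.

\begin{theorem}[Barwick--Glasman--Haine \cite{BGH}]\label{thm:exo}
There is an inverse system $(C_i)$ of finite layered categories with
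$$\Sh_\infty(X_{\et})\simeq\lim_i\Fun(C_i,\cS).$$
Under this equivalence, constructible sheaves of sets form the category $\colim_i\Fun(C_i,\mathrm{FinSet})$, and $\Gal(X)\simeq\lim_iC_i$. The resulting profinite group $\Aut(\bar x)$ is $\Gal(\Omega/k(x))$.
\end{theorem}

\begin{definition}
A \textbf{loop} of $X$ over $x$ is a pair $(\bar x,g)$, where $g\in\Aut(\bar x)$ is a pro-$p$ element, that is, $g^{p^n}\to1$. A loop $(\bar y,g')$ is a \textbf{specialization} of $(\bar x,g)$ if there is a morphism $s:\bar y\to\bar x$ with $sg'=gs$. We define the profinite set
$$L(X)=\lim_i\pi_0\Lambda C_i.$$
\end{definition}

Every loop has a class $[\bar x,g]\in L(X)$, which is unchanged by specialization and depends continuously on $g$. By compactness, every element of $L(X)$ is the class of a loop.

\begin{proposition}\label{prop:transport}
An equivalence $e:\Pet(X)\to\Pet(Y)$ induces a homeomorphism $\Phi:L(X)\to L(Y)$ commuting with the map $[\bar x,g]\mapsto[\bar x,g^p]$, and $e^{-1}$ induces $\Phi^{-1}$. Moreover, let $S\subset\Aut(\bar x)$ be a closed pro-$p$ subgroup. Then there are a geometric point $\bar y$ of $Y$ and a homomorphism of abstract groups $\varphi:S\to\Aut(\bar y)$, whose values are pro-$p$ elements, such that
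$$[\bar y,\varphi(g)]=\Phi[\bar x,g]\quad\text{for all }g\in S.$$
\end{proposition}

\begin{proof}
Write $M=M_{\bZ_p}$. For a pro-space $Z$, composition defines a map
$$\kappa_Z:M(Z)\to\prod_{k\ge1}\ \prod_{u\in\pi_0Z(V_k)}M(V_k)$$
to a product of discrete sets. Its image is a topological space which is functorial in $Z$. We identify this image for $Z=\Pet(X)$.

The maps $Z\to|C_i|\to|C_i|^\wedge_p$ and (\ref{eq:MP}) define $r:M(Z)\to L(X)$. A continuous homomorphism $P\to\Aut(\bar x)$ gives compatible functors $BP\to C_i$. It thus gives a geometric morphism $\cB P\to\Sh_\infty(X_{\et})$ and an element of $M_P(Z)$. For a loop, $r$ sends this element to the class of the loop, so $r$ is surjective.

By Lemma \ref{lem:limit}, each $u:Z\to V_k$ factors through some $|C_i|$. As $V_k$ is $p$-complete, it factors through $|C_i|^\wedge_p$. Hence $\kappa_Z=\iota\circ r$ with $\iota$ continuous. By Lemma \ref{lem:char}, and Lemma \ref{lem:limit} applied to $\cB\bZ_p$, the map $\iota$ is injective. Since $L(X)$ is compact, $\iota$ is a homeomorphism onto the image of $\kappa_Z$. We obtain a homeomorphism $\Phi$ with $\Phi\circ r=r\circ e_*$. It commutes with $p^{th}$ powers, since these are induced by an endomorphism of $\bZ_p$.

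Let $(D_i)$ be the system of Theorem \ref{thm:exo} for $Y$. For a finitely generated closed subgroup $P\subset S$, consider the continuous functors $\rho:BP\to D_i$ such that, for every $g\in P$, the component of $\rho(g)$ in $\Lambda D_i$ is the image of $\Phi[\bar x,g]$. With their isomorphisms, they form a finite groupoid. It is nonempty: take the element of $M_P(\Pet(X))$ defined by $P\subset\Aut(\bar x)$, push it forward to $|D_i|^\wedge_p$ along $e$, and use (\ref{eq:MP}) and its naturality for the maps $\bZ_p\to P$. By compactness, the limit of these groupoids over all $P$ and $i$ is nonempty. An object of the limit is a pair $(\bar y,\varphi)$ as required.
\end{proof}

\section{Separating loops}\label{sec:sep}

In this section we show that $L(X)$ remembers the point over which a loop lies, provided that the loop is nontrivial and cannot be specialized to another point.

\subsection{Kummer characters}

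Fix compatible roots of unity $\zeta_{p^n}\in\bC$, and let $(\bar x,g)$ be a loop. If $g$ fixes $u\in\Omega^\times$, define $\chi_g(u)\in\bZ_p$ by
$$g(u^{1/p^n})=\zeta_{p^n}^{\chi_g(u)}u^{1/p^n}\quad\text{for all }n.$$
An arbitrary $u$ is fixed by some $g^{p^k}$, and we put $\chi_g(u)=p^{-k}\chi_{g^{p^k}}(u)$. This defines a $g$-invariant homomorphism $\chi_g:\Omega^\times\to\bQ_p$ which vanishes on $\bC^\times$. By Kummer theory over the fixed field of $g$, it is nonzero if $g\ne1$.

Let $(\bar y,g')$ be a specialization of $(\bar x,g)$, and let $\cO^+$ be the integral closure in $\Omega$ of the image of $\cO^{sh}_{X,\bar y}$. This image is a henselian domain, so $\cO^+$ is local. Its residue field is the field of $\bar y$, on which $g$ induces $g'$. Roots of units of $\cO^+$ lie in $\cO^+$, so
\begin{equation}\label{eq:unit}
\chi_g(u)=\chi_{g'}(\bar u)\quad\text{for every unit }u\in\cO^+\text{ with residue }\bar u.
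\end{equation}

In the other direction, let $\Spec B$ be an affine neighborhood of $x$, and let $R$ be the integral closure in $\Omega$ of the image of $B$. Monic polynomials split over $R$, so its local rings are strictly henselian. A $g$-stable prime $\fq\subset R$ therefore defines a specialization of $(\bar x,g)$. If $\fq\ne0$, it lies over a point other than $x$.

\begin{definition}
An element $h\in R\setminus\bC$ is \textbf{active} if $\chi_g(h-c)\ne0$ for at least two constants $c\in\bC$.
\end{definition}

The reason for taking two constants is that a specialization can send $h$ to at most one of them. This device is borrowed from the theory of rigid elements in valuation theory \cite{Ware}. Related open and closed sets occur in the \'etale-open topology of \cite{JTWY}.

\begin{lemma}\label{lem:active}
Suppose that $g\ne1$ and that no nonzero prime of $R$ is $g$-stable. Then $R$ contains an active element, and so does every nonzero prime of $R$.
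\end{lemma}

\begin{proof}
Write $\chi=\chi_g$. The ring $R$ has finite Krull dimension. By a theorem of Artin \cite{Art}, the sum of two primes of $R$ is either prime or the unit ideal.

We use the following interpolation. Suppose that $u_0+\dots+u_d=1$ with all $u_i\in R$ nonzero, and choose distinct constants $c_0,\dots,c_d$. The polynomial
$$\Psi(t)=\sum_iu_i\prod_{j\ne i}(t-c_j)$$
is monic of degree $d$. If $\alpha_1,\dots,\alpha_d\in R$ are its roots, then evaluation at $c_i$ gives
\begin{equation}\label{eq:interp}
\chi(u_i)=\sum_{l=1}^d\chi(\alpha_l-c_i).
\end{equation}
If all $d+1$ values $\chi(u_i)$ are nonzero, then some root is active, by the pigeonhole principle. If $d=2$ and $u_0,u_1$ lie in a prime $\fq$, then the roots are $c_0$ and $c_1$ modulo $\fq$.

\emph{Step 1: $R$ has an active element.} Suppose not, and let $E$ be the set of nonzero $u\in R$ with $\chi(u)\ne0$. It is nonempty because $g\ne1$. For $r\in R$ there is $c\in\bC^\times$ with $r+c\ne0$ and $\chi(r+c)=0$. So for $u\in E$, the element $ru=(r+c)u-cu$ is a sum of elements of $E$. By interpolation, $1$ is not such a sum. Hence $E$ lies in a prime.

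Let $\fq_1,\fq_2$ be incomparable primes containing $E$. By Artin's theorem there is a largest prime $\fq$ contained in both. Let $u\notin\fq$. Then $uR$ meets the multiplicative set $(R\setminus\fq_1)(R\setminus\fq_2)$, say $uw=s_1s_2$ with $s_i\notin\fq_i$. After multiplying by suitable elements, we may assume that $s_1\in\fq_2$ and $s_2\in\fq_1$. In the identity
$$u\,(s_1w+s_2^2)=s_2\,(s_1^2+s_2u),$$
the factors $s_1w+s_2^2$ and $s_2$ lie outside $\fq_2$, and the last factor lies outside $\fq_1$. So $\chi(u)=0$, which shows that $E\subset\fq$. There is consequently a smallest prime containing $E$. It is nonzero and $g$-stable, a contradiction.

After an affine change of an active element, we obtain $u,v\in R$ with $u+v=1$ and $\chi(u),\chi(v)\ne0$. Let $\cQ$ be the set of primes $\fq$ such that $\chi$ vanishes on $1+\fq$, and hence on $\bC^\times+\fq$.

\emph{Step 2: a prime $\fq$ with no active element belongs to $\cQ$.} Suppose that $h\in\fq$ and $\chi(1-h)\ne0$. Then $\chi(h)=0$, as $h$ is not active. Interpolation for $(hu,hv,1-h)$ gives an active root which is congruent to a constant modulo $\fq$. Subtracting this constant gives an active element of $\fq$, a contradiction.

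\emph{Step 3: $\cQ$ is closed under sums.} Let $\fq,\fq'\in\cQ$. Suppose first that $e\in\fq$ and $1-e\in\fq'$, so that $\chi(e)=0$. Interpolation for $(eu,ev,1-e)$ gives roots $\alpha\equiv c_0$ and $\beta\equiv c_1$ modulo $\fq$. Then $\chi(\beta-c_0)=\chi(\alpha-c_1)=0$. By (\ref{eq:interp}), both $\chi(\alpha-c_0)=\chi(u)$ and $\chi(\beta-c_1)=\chi(v)$ are nonzero. But $\Psi(c_2)\in\fq'$, so one of $\alpha,\beta$ is congruent to $c_2$ modulo $\fq'$, and one of these two values vanishes. This contradiction shows that $\fq+\fq'$ is a proper ideal, and hence prime.

Now let $a\in\fq$ and $b\in\fq'$. The sum of the roots of $t^2+(2+a+b)t+ab$ lies outside $\fq+\fq'$, and their product lies in $\fq\cap\fq'$. So one root $\epsilon$ lies in $\fq\cap\fq'$. From
$$1+a+b=(1+a+\epsilon)(1+b+\epsilon)$$
we get $\chi(1+a+b)=0$, which completes Step 3.

It follows that $\cQ$ has a largest element. This prime is $g$-stable, so it is zero. Step 2 now finishes the proof.
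\end{proof}

\subsection{Open and closed sets of loops}

\begin{definition}
A set $W$ of loops is \textbf{constructible} if there is a finite partition of $X$ into locally closed subschemes, each equipped with a finite diagram of finite \'etale covers, with the following property. Whether $(\bar x,g)$ lies in $W$ depends only on the piece containing $x$, and on the isomorphism class of the fiber of its diagram at $\bar x$ together with the action of $g$.

The set $W$ is \textbf{stable} over an open set $U$ if, whenever $a$ and a specialization $a'$ both lie over $U$, we have $a\in W$ if and only if $a'\in W$.
\end{definition}

\begin{lemma}\label{lem:clopen}
A constructible set $W$ which is stable over $X$ is the preimage of an open and closed subset of $L(X)$.
\end{lemma}

\begin{proof}
The partition and the covers are encoded by finitely many constructible sheaves and maps between them, which come from some $C_i$. So $W$ is the preimage of a set of isomorphism classes in $\Lambda C_i$. Let $W_j$ be the preimage of this set in $\Lambda C_j$, for $j\ge i$. Consider the finite groupoid of arrows of $\Lambda C_j$ with exactly one end in $W_j$. The limit of these groupoids is empty, by stability. By compactness one of them is empty, and then $W_j$ is a union of components.
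\end{proof}

\begin{proposition}\label{prop:sep}
Let $X$ be quasi-projective. Let $a=(\bar x,g)$ be a loop with $g\ne1$, all of whose specializations lie over $x$. For every open neighborhood $O$ of $x$, there is a constructible set $W\ni a$ which is stable over $X$ and consists of loops over $O$.
\end{proposition}

\begin{proof}
Suppose first that $X=\Spec B$. We may take $O=\{f\ne0\}$ with $f\in B$. By Lemma \ref{lem:active}, every prime of $R$ containing $f$ contains an active element, and active elements exist. Hence there is a relation
$$h_1\cdots h_r=fe$$
in $R$, with $r\ge1$ and all $h_j$ active. Choose constants $c_j\ne c_j'$ and $m\ge0$ such that all $\chi_g(h_j-c_j)$ and $\chi_g(h_j-c_j')$ lie outside $p^m\bZ_p$.

We lift this relation to a finite free $B$-algebra $B'$. Adjoin to $B$ roots $t_1,\dots,t_r,\tilde e$ of monic polynomials over $B$ satisfied by $h_1,\dots,h_r,e$. Then adjoin a root $\epsilon$ of the monic equation $\prod_j(t_j+\epsilon)=f\tilde e$, and put $\tilde h_j=t_j+\epsilon$. Sending $\epsilon$ to $0$ gives a $B$-algebra map $B'\to R$ with $\tilde h_j\mapsto h_j$.

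Let $W$ be the set of loops $(\bar z,\gamma)$ such that $\bar z$ has a lift to $\Spec B'$ at which all the functions $\tilde h_j-c_j$ and $\tilde h_j-c_j'$ take nonzero values $w$ with $\chi_\gamma(w)\notin p^m\bZ_p$. Then $a\in W$. If $f$ vanishes at $\bar z$, then some $\tilde h_j$ vanishes at each lift, and the condition fails. So $W$ consists of loops over $O$.

If $p^n$ is at least the rank of $B'$, then $\gamma^{p^n}$ fixes every lift. The condition on $w$ says that $\gamma^{p^n}$ moves its $p^{m+n}$-th roots. The schemes of lifts and of such roots are finite over $X$, so their reductions become \'etale over the pieces of a suitable partition. Thus $W$ is constructible.

To prove stability, let $(\bar z',\gamma')$ be a specialization of $(\bar z,\gamma)$, with associated local ring $\cO^+$. Every lift of $\bar z$ is an $\cO^+$-point of $\Spec B'$. Every lift of $\bar z'$ is the reduction of such a point, because monic polynomials split over $\cO^+$. If the reduction of a lift satisfies the condition, then so does the lift, by (\ref{eq:unit}). Conversely, suppose that a lift of $\bar z$ satisfies it. If $\tilde h_j-c_j$ were not a unit of $\cO^+$, then $\tilde h_j-c_j'$ would reduce to a nonzero constant, and $\chi_\gamma$ would vanish on it by (\ref{eq:unit}). So $\tilde h_j-c_j$ is a unit, and so is $\tilde h_j-c_j'$ by symmetry. By (\ref{eq:unit}) again, the reduction satisfies the condition.

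Now let $X$ be quasi-projective. Any two points lie in an affine open set, so $X$ is covered by finitely many affine open sets $U_l$ containing $x$. Shrink $O$ so that it lies in all of them. The affine case gives constructible sets $W_l\ni a$ of loops over $O$, with $W_l$ stable over $U_l$. Let $W=\bigcap_lW_l$, and let $b'$ be a specialization of a loop $b$. If $b'\in W$, then both loops lie over $O$, so $b\in W$. If $b\in W$, choose $l$ such that $b'$ lies over $U_l$. Then $b'\in W_l$, so again both loops lie over $O$, and $b'\in W$.
\end{proof}

\section{A reconstruction theorem}\label{sec:rec}

In this section $X$ is integral, quasi-projective and of positive dimension. Let $\eta$ be its generic point, $K$ its function field, and $G=\Aut(\bar\eta)$ the absolute Galois group of $K$. Fix a pro-$p$ Sylow subgroup $S\subset G$. Every pro-$p$ element $g\in G$ is conjugate to an element of $S$, and we write $[g]=[\bar\eta,g]$. By Kummer theory, the maximal abelian pro-$p$ quotient of $G$ is
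$$H=\Hom(K^\times,\bZ_p).$$
The map $S\to H$ is surjective. It sends $g$ to the restriction of $\chi_g$, which we still call $\chi_g$. For a closed point $y$ of the normalization $X^\nu$, put
$$T_y=\{\chi\in H:\chi(\cO_{X^\nu,y}^\times)=0\},\qquad T=\bigcup_yT_y.$$
We will show that $\Pet(X)$ determines the pair $(H,T)$, and that this pair determines the Zariski topology of $X^\nu$.

Call $g\in S$ \emph{generic} if for every point $z\ne\eta$ of $X$ there is $f\in1+\fm_z$ with $\chi_g(f)\ne0$. Then $g\ne1$, and the powers $g^{p^k}$ are generic too. By (\ref{eq:unit}), every specialization of $(\bar\eta,g)$ lies over $\eta$.

\begin{lemma}\label{lem:generic}
\leavevmode
\begin{itemize}
\item[1)] The generic elements are dense in $S$.
\item[2)] If $g$ is generic, then every loop of class $[g]$ lies over $\eta$.
\item[3)] Let $g$ be generic and let $N\subset G$ be an open normal subgroup. Then $[g]$ has a neighborhood in $L(X)$ such that every pro-$p$ element of $G$ with class in this neighborhood is conjugate to $g$ modulo $N$.
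\item[4)] For every loop $(\bar x,\gamma)$ there are $k\ge0$ and $g\in S$ with $[\bar x,\gamma^{p^k}]=[g]$.
\end{itemize}
\end{lemma}

\begin{proof}
1) Let $g\in S$, and let $N$ be an open normal subgroup with fixed field $K'$. For $z\ne\eta$ choose a nonzero $t\in\fm_z$. The elements $1-ct$, $c\in\bC^\times$, are linearly independent in $\bC(t)^\times/p$. The map $\bC(t)^\times/p\to K'^\times/p$ has finite kernel, because $K'$ is finitely generated over $\bC(t)$. So the image of $1+\fm_z$ in $K'^\times/p$ has dimension $|\bC|$. Since $X$ has $|\bC|$ points, transfinite induction gives elements $f_z\in1+\fm_z$, one for each $z\neq\eta$, which are linearly independent in $K'^\times/p$. The group $S\cap N$ is a Sylow subgroup of $N$, so it surjects onto $\Hom(K'^\times,\bZ/p)$. Hence there is $n\in S\cap N$ with $\chi_{gn}(f_z)\equiv1$ modulo $p$ for all $z$, and $gn$ is generic.

2) For $z\ne\eta$, apply Proposition \ref{prop:sep} and Lemma \ref{lem:clopen} with $O=X\setminus\overline{\{z\}}$.

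3) Choose a dense open set $O$ over which $K'/K$ extends to a $G/N$-torsor. A loop over $O$ has a monodromy, which is a conjugacy class in $G/N$ and is unchanged by specialization within $O$. Take $W$ as in Proposition \ref{prop:sep}. The loops in $W$ with the same monodromy as $g$ form a constructible set which is stable over $X$. Apply Lemma \ref{lem:clopen}.

4) Take an affine neighborhood $\Spec B$ of $x$, and a prime $\fq$ over $x$ in the integral closure of $B$ in $\overline K$. Identify its residue field with the field of $\bar x$. The stabilizer of $\fq$ in $G$ surjects onto the absolute Galois group of $k(x')$, where $x'\in X^\nu$ is the point under $\fq$. That group is open in $\Aut(\bar x)$, so it contains some $\gamma^{p^k}$. Lift this to a pro-$p$ element of the stabilizer, and conjugate the lift into $S$.
\end{proof}

\begin{lemma}\label{lem:trivial}
$T$ is the set of characters $\chi_g$ of those pro-$p$ elements $g\in G$ for which $[g]=[1]$.
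\end{lemma}

\begin{proof}
Every loop $(\bar x,1)$ has class $[1]$. In particular, this class is represented over every closed point. Suppose that $[g]=[1]$, and choose a specialization $(\bar x,g')$ of $(\bar\eta,g)$ with $\dim\overline{\{x\}}$ minimal. If $g'\ne1$, then $x$ is not closed, and we get a contradiction from Proposition \ref{prop:sep} and Lemma \ref{lem:clopen}, taking for $O$ the complement of a closed point. So $g'=1$, and $x$ is closed by minimality. The ring $\cO^+$ of this specialization dominates the local ring of a closed point $y\in X^\nu$. By (\ref{eq:unit}), $\chi_g\in T_y$.

Conversely, let $A$ be the local ring of a closed point $y\in X^\nu$. Let $A^h\subset\overline K$ be a henselization, with fraction field $K^h$. Every pro-$p$ element of $\Gal(\overline K/K^h)$ specializes to a loop over a closed point, and so has class $[1]$. It suffices to show that this group maps onto $T_y$, since its Sylow subgroups then do too. By Kummer theory, and since the image is closed, this amounts to
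$$K^\times\cap(K^{h\times})^{p^n}=A^\times(K^\times)^{p^n}\quad\text{for all }n.$$
Units are $p^n$-th powers by Hensel's lemma. Let $f$ belong to the left side. The map $A\to A^h$ is faithfully flat and ind-\'etale, so $\operatorname{div}f=p^nD$ for a Weil divisor $D$ on $\Spec A$. This divisor becomes principal over $A^h$, so it is principal by faithfully flat descent. Hence $f$ belongs to the right side.
\end{proof}

Now let $Y$ satisfy the same hypotheses as $X$. We use subscripts to distinguish the objects attached to the two schemes.

\begin{proposition}\label{prop:abelian}
If $\Pet(X)\simeq\Pet(Y)$, then there is an isomorphism $\Theta:H_X\to H_Y$ with $\Theta(T_X)=T_Y$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:transport} to $S_X$ to get $\Phi$, $\bar y$ and $\varphi$. Choose a generic $h_0\in S_Y$. By Lemma \ref{lem:generic}, 4), after replacing $h_0$ by a power we have $[h_0]=\Phi[g_0]$ for some $g_0\in S_X$. By Lemma \ref{lem:generic}, 2), the point $\bar y$ lies over the generic point of $Y$. Thus, using symmetry, we have homomorphisms
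$$\varphi:S_X\to G_Y,\qquad\psi:S_Y\to G_X$$
with $[\varphi(g)]=\Phi[g]$ and $[\psi(h)]=\Phi^{-1}[h]$. Let $\theta:S_X\to H_Y$ be the homomorphism $g\mapsto\chi_{\varphi(g)}$. The map $g\mapsto\Phi[g]$ is continuous, so Lemma \ref{lem:generic}, 3), applied to $h_0$, shows that $\theta$ is continuous at $g_0$. It is therefore continuous.

We claim that $\theta$ factors through $H_X$. Fix an open subgroup $M\subset H_Y$, and an open normal subgroup $N\subset G_X$ with $\theta(S_X\cap N)\subset M$. The focal subgroup theorem describes the kernel of the map from a Sylow $p$-subgroup of a finite group to the maximal abelian $p$-quotient of that group. This kernel is generated by the elements $g^{-1}g'$, where $g,g'$ lie in the Sylow subgroup and are conjugate in the whole group. Applying this to $G_X/N$, it suffices to show that $\theta(g)\equiv\theta(g')$ modulo $M$ whenever $g,g'\in S_X$ are conjugate in $G_X/N$.

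By density we may assume that $g$ is generic. Let $W$ be an open neighborhood of $[g]$ as in Lemma \ref{lem:generic}, 3). The open set $\Phi(W)$ contains $[\varphi(g)]$, which is the class of an element of $S_Y$. By density it contains $[h]$ for some generic $h\in S_Y$. Then $[\psi(h)]\in W$, so $\psi(h)$ has a conjugate in $gN$. That conjugate lies in a Sylow subgroup of $S_XN$, and all such subgroups are conjugate to $S_X$ under $N$. Hence $\psi(h)$ has a conjugate $g_1\in S_X\cap gN$. In the same way it has a conjugate $g_1'\in S_X\cap g'N$. Now
$$[\varphi(g_1)]=[h]=[\varphi(g_1')].$$
Since $h$ is generic, Lemma \ref{lem:generic}, 3) gives $\theta(g_1)=\chi_h=\theta(g_1')$. As $\theta(g)\equiv\theta(g_1)$ and $\theta(g')\equiv\theta(g_1')$ modulo $M$, the claim follows.

So $\varphi$ induces a continuous homomorphism $\Theta:H_X\to H_Y$. Likewise $\psi$ induces $\Theta':H_Y\to H_X$. Let $g\in S_X$ be generic, and let $h\in S_Y$ be conjugate to $\varphi(g)$. Then $[\psi(h)]=[g]$, so $\Theta'\Theta(\chi_g)=\chi_{\psi(h)}=\chi_g$. By density and symmetry, $\Theta$ and $\Theta'$ are inverse to each other. Finally $\Phi[1]=[\varphi(1)]=[1]$, so Lemma \ref{lem:trivial} gives $\Theta(T_X)\subset T_Y$ and $\Theta'(T_Y)\subset T_X$.
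\end{proof}

For $\chi\in H$, put $Z(\chi)=\{y\in X^\nu(\bC):\chi\in T_y\}$.

\begin{lemma}\label{lem:zariski}
The sets $Z(\chi)$ are Zariski closed, and generate the Zariski topology of $X^\nu(\bC)$. The map $y\mapsto T_y$ is a bijection onto the set of maximal subgroups of $H$ contained in $T$.
\end{lemma}

\begin{proof}
For $f\in K^\times$, let $U_f$ be the open set on which $f$ is a unit. The complement of $Z(\chi)$ is the union of the $U_f$ with $\chi(f)\ne0$, so $Z(\chi)$ is closed. For a prime divisor $D$ we have $Z(\ord_D)=D(\bC)$. Indeed, if $y\notin D$, then on an affine open set containing $y$ and meeting $D$ there is a function vanishing on $D$ but not at $y$; the other inclusion is clear. On a quasi-projective variety, every proper closed subset is an intersection of finite unions of prime divisors. This proves the first assertion. It also shows that $T_y\subset T_{y'}$ only if $y=y'$.

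It remains to show that every subgroup $A\subset T$ lies in some $T_y$. Choose $\chi\in A$ with $Z(\chi)$ minimal. This set is nonempty, as $\chi\in T$. Let $\chi'\in A$. The complement of $Z(\chi')$ is covered by finitely many $U_f$ with $\chi'(f)\ne0$. Choose an integer $n$ such that $\chi+n\chi'$ is nonzero on each of these $f$. Then $Z(\chi+n\chi')\subset Z(\chi')$, and hence
$$Z(\chi+n\chi')=Z(\chi)\cap Z(\chi').$$
By minimality, $Z(\chi)\subset Z(\chi')$. So $A\subset T_y$ for every $y\in Z(\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $\Theta$ as in Proposition \ref{prop:abelian}. By Lemma \ref{lem:zariski}, there is a bijection $\beta:X^\nu(\bC)\to Y^\nu(\bC)$ with $\Theta(T_y)=T_{\beta(y)}$. It carries $Z(\chi)$ onto $Z(\Theta\chi)$, so it is a homeomorphism for the Zariski topologies. The points of a scheme of finite type over $\bC$ are the irreducible closed subsets of its space of closed points. Hence $\beta$ extends to a homeomorphism $X^\nu\to Y^\nu$.
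\end{proof}

\begin{example}
The surface $\mathbb P^1\times\mathbb P^1$ and the Hirzebruch surface $\Sigma_2$ are diffeomorphic. By Theorem \ref{thm:A}, the protruncated \'etale homotopy type of each is the profinite completion of $S^2\times S^2$. On $\mathbb P^1\times\mathbb P^1$, being equal or disjoint is a transitive relation on irreducible curves. On $\Sigma_2$ it is not, because the negative section is disjoint from two sections which meet each other. So the surfaces are not Zariski homeomorphic, and Theorem \ref{thm:B} gives
$$\Pet(\mathbb P^1\times\mathbb P^1)\not\simeq\Pet(\Sigma_2).$$
By Corollary \ref{cor:B}, the surfaces $\Sigma_{2n}$, $n\ge0$, give infinitely many \'etale homotopy types on this one smooth manifold.
\end{example}

\begin{thebibliography}{99}

\bibitem{Art} M. Artin, \emph{On the joins of Hensel rings}, Adv. Math. 7 (1971).

\bibitem{AM} M. Artin and B. Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

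\bibitem{At} M. F. Atiyah, \emph{Characters and cohomology of finite groups}, Publ. Math. IH\'ES 9 (1961).

\bibitem{BGH} C. Barwick, S. Glasman and P. Haine, \emph{Exodromy}, arXiv:1807.03281.

\bibitem{BLO1} C. Broto, R. Levi and B. Oliver, \emph{Homotopy equivalences of $p$-completed classifying spaces of finite groups}, Invent. Math. 151 (2003).

\bibitem{BLO2} C. Broto, R. Levi and B. Oliver, \emph{The homotopy theory of fusion systems}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Car} D. Carchedi, \emph{On the \'etale homotopy type of higher stacks}, Higher Structures 5 (2021); arXiv:1511.07830.

\bibitem{CHW} M. Carlson, P. Haine and S. Wolf, \emph{Reconstruction of schemes from their \'etale topoi}, arXiv:2407.19920.

\bibitem{CO} B. Castle and R. O'Gorman, \emph{Topological reconstruction theorems over uncountable algebraically closed fields}, arXiv:2607.14472.

\bibitem{CM} D. Clausen and A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).

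\bibitem{GMac} M. Goresky and R. MacPherson, \emph{Intersection homology theory}, Topology 19 (1980).

\bibitem{GM} J. P. C. Greenlees and J. P. May, \emph{Generalized Tate cohomology}, Mem. Amer. Math. Soc. 113 (1995).

\bibitem{Cond} P. Haine, T. Holzschuh, M. Lara, C. Mair, L. Martini and S. Wolf, \emph{The condensed homotopy type of a scheme}, arXiv:2510.07443.

\bibitem{HHW} P. Haine, T. Holzschuh and S. Wolf, \emph{Nonabelian basechange theorems \& \'etale homotopy theory}, arXiv:2304.00938.

\bibitem{HKR} M. Hopkins, N. Kuhn and D. Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13 (2000).

\bibitem{JTWY} W. Johnson, C.-M. Tran, E. Walsberg and J. Ye, \emph{The \'etale-open topology and the stable fields conjecture}, J. Eur. Math. Soc. 26 (2024).

\bibitem{KLOS} J. Koll\'ar, M. Lieblich, M. Olsson and W. Sawin, \emph{Topological reconstruction theorems for varieties}, arXiv:2003.04847. See also \emph{What determines an algebraic variety?}, Ann. of Math. Stud. 216, 2023.

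\bibitem{HTT} J. Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170, 2009.

\bibitem{SAG} J. Lurie, \emph{Spectral algebraic geometry}, book manuscript, 2018.

\bibitem{SS} A. Schmidt and J. Stix, \emph{Anabelian geometry with \'etale homotopy types}, Ann. of Math. 184 (2016).

\bibitem{TV} B. To\"en and G. Vezzosi, \emph{Homotopical algebraic geometry II}, Mem. Amer. Math. Soc. 193 (2008).

\bibitem{Voe} V. Voevodsky, \emph{\'Etale topologies of schemes over fields of finite type over $\bQ$}, Izv. Akad. Nauk SSSR Ser. Mat. 54 (1990).

\bibitem{Ware} R. Ware, \emph{Valuation rings and rigid elements in fields}, Canad. J. Math. 33 (1981).

\bibitem{YZ} J.-K. Yu and L. Zhang, \emph{A comparison theorem for the pro-\'etale fundamental group}, arXiv:2206.01383.

\end{thebibliography}

\end{document}
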